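# Explosivity at Criticality in 1-d Activated Random Walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Activated Random Walk on $\mathbb Z$ is known to be explosive above its critical density and not below it. We treat the critical density itself. An i.i.d. configuration of sleeping particles is not explosive there: the avalanche started by one particle is finite, and the number of sites it visits has a tail of order $n^{-1/2}$. Above criticality the explosion probability vanishes linearly, and below it the mean avalanche length has a simple pole. One constant governs all three asymptotics. Independence cannot be replaced by ergodicity, since we also construct an explosive ergodic configuration of exactly critical density.

## 1. Introduction

Activated Random Walk (ARW) on $\mathbb Z$ is a conservative particle system with a sleep rate $\lambda\in(0,\infty)$. An active particle jumps at rate $1$ to a uniformly chosen neighbor, and it falls asleep at rate $\lambda$ when it has its site to itself. A sleeping particle, written $\mathfrak s$, stays put until another particle arrives and wakes it. The model is studied as an example of self-organized criticality [11, 12], where the basic observable is the response of a quiescent system to a single perturbation.

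The system *fixates* if activity eventually ceases at each site, and otherwise it *stays active*. Rolla, Sidoravicius, and Zindy [14] proved that there is a number $\rho_c=\rho_c(\lambda)$ such that any ergodic configuration of active particles fixates a.s. if its density is below $\rho_c$ and stays active a.s. if its density is above $\rho_c$. It is known that $0<\rho_c<1$ [13, 8].

A configuration is *explosive* if waking one occupied site makes the system stay active with positive probability. Rolla conjectured that supercritical configurations are explosive [12]. On $\mathbb Z$, Brown, Hoffman, and Son [4] proved this for i.i.d. laws. Forien, Hoffman, Johnson, Meisel, Richey, and Rolla [6] then showed that an ergodic configuration of density $\rho$ is a.s. explosive if $\rho>\rho_c$ and a.s. not explosive if $\rho<\rho_c$. Their theorem leaves out $\rho=\rho_c$ and gives no rate as $\rho\to\rho_c$. We address both points.

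Under $\mathbf P_\rho$, put an active particle at the origin and, independently, a sleeping particle at each other site with probability $\rho$. Let $\tau$ be the number of sites other than the origin that are ever visited. Let $\theta(\rho)$ be the probability that the system stays active, and put $\varsigma^2=\rho_c(1-\rho_c)$.

**Theorem 1.1.** *For every $\lambda$ we have $\theta(\rho)=\mathbf P_\rho(\tau=\infty)$, and there is a constant $\kappa=\kappa(\lambda)\in(0,\infty)$ such that:*

*(a) $\theta(\rho_c)=0$, and $\mathbf P_{\rho_c}(\tau>n)\sim\kappa\sqrt{2/(\pi\varsigma^2n)}$ as $n\to\infty$;*

*(b) $\theta(\rho)\sim 2\kappa(\rho-\rho_c)/\varsigma^2$ as $\rho\downarrow\rho_c$;*

*(c) $\mathbf E_\rho\tau\sim\kappa/(\rho_c-\rho)$ as $\rho\uparrow\rho_c$.*

Thus an i.i.d. configuration of sleeping particles is explosive if and only if $\rho>\rho_c$. One might hope for the same equivalence for all ergodic laws, but it is false.

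**Theorem 1.2.** *For every $\lambda$ there is an ergodic law on $\{0,\mathfrak s\}^{\mathbb Z}$ of density $\rho_c$ that is a.s. explosive.*

We encode odometers by a variant of the layer percolation of Hoffman, Johnson, and Junge [7]. The main tool is a bound of order $n^{1/2-c}$ on the fluctuations of that process. Its proof adapts a strategy that Basu, Sidoravicius, and Sly [2, 3] developed for first-passage percolation. They work at record scales, apply Kesten's martingale method [10] to blocks, and improve it by a multiscale delocalization argument; see also [1].

**Remark 1.3.** Johnson, Junge, and Meisel [9] prove heavy tails for avalanches in the stationary state of the driven-dissipative chain. The exponent there is expected to differ from $1/2$, and Theorem 1.1 does not determine it. We do not compute $\kappa$ or characterize the explosive critical ergodic laws. Our arguments are specific to symmetric nearest-neighbor walks on $\mathbb Z$.

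## 2. Proofs

We use the site-wise construction of ARW and its monotonicity in the initial configuration [12]. A site is *visited* if it ever holds an active particle. Constants $c,C>0$ depend only on $\lambda$ unless we say otherwise. An event indexed by $n$ holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $Ce^{-n^c}$. We omit harmless integer parts.

Here is the plan. Let $M$ be the number of particles found at the $\tau$ visited sites, minus $\rho_c\tau$. As sites are discovered, this quantity performs a random walk. We show that at criticality the avalanche ends with $|M|\le\tau^{1/2-\epsilon}$, so that $\tau$ behaves like a hitting time of zero. Wald's likelihood ratio identity then gives Theorem 1.1, with $\kappa=-\mathbf E_{\rho_c}M$. For this to work, the noise of the dynamics must be smaller than the noise of the configuration. That is Proposition 2.3, whose proof occupies Sections 2.2–2.4.

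### 2.1. Odometers as paths

Read the jump instructions at site $l$ as a lattice path $\Gamma_l$ from $(0,0)$. A left jump increases the first coordinate and a right jump the second. Give a vertex the mark $\mathsf m_l=1$ if a sleep instruction occurs before the next jump, and $\mathsf m_l=0$ otherwise.

*Row* $i$ of $\Gamma_l$ is $\{(i,r):R_l(i)\le r\le R_l(i+1)\}$, where $R_l(0)=0$ and the increments of $R_l$ are i.i.d. geometric with mean $1$. The marks are i.i.d. as well. We add independent rows for $i<0$.

Fix particle counts $\sigma_l$, and call the site index *time*. A *state* is a pair $(x,v)\in\mathbb Z^2$, its *position* and *velocity*. A *path* is a sequence of states with

$$(x_{l-1}+v_{l-1},\,x_l)\in\Gamma_l,\qquad v_l\le v_{l-1}+\mathsf m_l(x_{l-1}+v_{l-1},x_l)-\sigma_l.\tag{2.1}$$

In particular, the final velocity of a path may always be lowered. The words *above* and *below* refer to position.

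A path is *nonnegative* if all $x_l$ and $x_l+v_l$ are nonnegative. It then prescribes $x_l$ jumps from $l$ to $l+1$ and $x_l+v_l$ jumps back, and (2.1) says that at most $\mathsf m_l$ particles remain at $l$. This gives two facts.

**(O1)** If the system fixates, its jump counts form a nonnegative path across any interval of sites that are visited or initially vacant.

**(O2)** Given a nonnegative path across an interval, no site of the interval makes more jumps than prescribed, as long as no more particles enter at either end than prescribed.

To see (O2), consider the first jump in excess. While that stack stands at the prescribed vertex, the site holds at most $\mathsf m_l$ particles. So the site is empty, or its lone particle falls asleep and is not woken. Either way the jump cannot occur.

We use two symmetries. *Reflection* exchanges left and right. It reverses time, maps $(x,v)$ to $(x+v,-v)$, and preserves the law of the nonnegative paths. Reflected statements use their own extension of the stacks, which affects no nonnegative path.

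For the second symmetry, define the *trajectory* with velocities $(u_l)$ by $y_l=R_l(y_{l-1}+u_{l-1})$. A path that starts at or above it with velocities at least $u_l$ stays at or above it. A path that starts at or below it with velocities at most $u_l-1$ stays at or below it and uses only lower rows.

Translating each $\Gamma_l$ by $-(y_{l-1}+u_{l-1},y_l)$ gives stacks with the original law. The states $(x_l-y_l,v_l-u_l)$ then satisfy (2.1) with $\sigma_l+u_l-u_{l-1}$ in place of $\sigma_l$. We call this *shearing*. After shearing, the rows below the trajectory are independent of the remaining rows.

**Lemma 2.1 (splicing).** *Suppose a path $P$ is weakly below a path $Q$ at time $l$ and strictly above it at a later time $l'$. Then for some $l\le j<l'$ one obtains a path by following $P$ up to time $j$, lowering the velocity to a value no smaller than that of $Q$, and following $Q$ afterwards.*

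*Proof.* Let $j+1$ be the first time after $l$ at which $P$ is strictly above $Q$. Then $x_j^P\le x_j^Q$, and monotonicity of $\Gamma_{j+1}$ gives $x_j^P+v_j^P\ge x_j^Q+v_j^Q$. The velocity $x_j^Q+v_j^Q-x_j^P$ lies between $v_j^Q$ and $v_j^P$ and leads to the row used by $Q$. ∎

If $P$ is still below $Q$ one step after its start, the splice retains the initial state of $P$.

**Lemma 2.2.** *If $|u_l|\le V$ and $1\le q^2\le V$, then with probability at least $1-2ne^{-cq^2}$,*

$$\Big|y_j-y_0-\sum_{l<j}u_l\Big|\le q\sqrt{j(|y_0|+jV)}\qquad\text{for all }j\le n.$$

*Proof.* The expression inside the absolute value is a martingale. Until the bound first fails, its increments up to time $j$ are sums of at most $3(|y_0|+jV)$ centered geometric variables. Apply the exponential Chebyshev inequality for each $j$. ∎

Let $X_n\in[0,n]$ be the largest velocity reachable from $(0,0)$ in $n$ steps when $\sigma\equiv0$. By shearing, $\mathbf EX_n$ is superadditive. Put

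$$\rho_*=\lim\frac{\mathbf EX_n}{n}=\sup\frac{\mathbf EX_n}{n},\qquad \bar X_n=X_n-\rho_*n,\qquad \bar v_l=v_l+\sum_{i=1}^{l}(\sigma_i-\rho_*).$$

We call $\bar v_l$ the *normalized velocity*. The law of its increments, jointly over all paths from a given state, depends neither on that state nor on $\sigma$. We will see that $\rho_*=\rho_c$.

Let $b_n$ be the least integer $b\ge1$ such that, with probability at least $1/2$, some path from $(0,0)$ has $|\bar v_l|\le b$ for all $l\le n$. Let $g_n=\inf\{g:\mathbf Ee^{\bar X_n^+/g}\le2\}$, and define

$$a_n=\max_{m\le n}\,(n/m)^{0.4}\max(b_m,g_m).$$

Then $n^{0.4}\le a_n\le2n$, and $a_m\le(m/n)^{0.4}a_n$ for $m\le n$. Call $n$ a *record* if $a_n=\max(b_n,g_n)$.

**Proposition 2.3.** *There is $0<\epsilon\le1/2000$ such that $a_n\le Cn^{1/2-20\epsilon}$.*

In proving this we may assume that there are infinitely many records, since otherwise $a_n\le Cn^{0.4}$.

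**Lemma 2.4.** *From any given state, with probability at least $1-Ce^{-ct}$, no path has $\bar v_l>\bar v_0+ta_n$ for some $l\le n$, and some path has $\bar v_l\ge\bar v_0-ta_n$ for all $l\le n$.*

*Proof.* Suppose that with probability $p$ some path keeps $|\bar v_l-\bar v_0|\le b$. Take one step and lower the velocity by $(2b+1)i$, for $0\le i<K$. The $K$ resulting attempts are separated by trajectories, so they are independent. Hence

$$\mathbf P\big(\text{some path keeps }\bar v_0-3bK-1\le\bar v_l\le\bar v_0+b\big)\ge1-(1-p)^K.\tag{2.2}$$

This proves the second claim. For the first, stop when the level $\bar v_0+ta_n$ is first exceeded and continue to time $n$ by the second claim. The probability in question is therefore at most $2\mathbf P(\bar X_n\ge(t-C)a_n)$. ∎

### 2.2. Uniform estimates

Until the end of Section 2.4, take $\sigma_l=\lfloor\rho_*l\rfloor-\lfloor\rho_*(l-1)\rfloor$. Increments of $v$ and $\bar v$ then differ by less than $1$.

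Let $a_n\le a\le n^2$ and $\gamma=n^{0.85}a$. Apply Lemma 2.2 with $q=n^{0.02}$ and a union bound. W.o.p., for all paths in the time interval $[0,n]$ that start at a position $|x|\le n^{1.01}a$, and for all $|u|\le n^{0.01}a$,

$$\begin{gathered}\text{velocities}\ge u\text{ for }j\text{ steps force displacement}\ge ju-\gamma,\\ \text{velocities}\le u\text{ for }j\text{ steps force displacement}\le ju+\gamma.\end{gathered}\tag{2.3}$$

The reflected statement holds too.

Let $z=(x,v)$ be a state at a time in an interval $J$. Its *forward error* is the least $e$ with these two properties:

- every path from $z$ within $J$ has velocities at most $v+e$ (the *gain part*);
- some path from $z$ to the end of $J$ has velocities at least $v-e$ (the *loss part*).

The latter path stays within $e$ of velocity $v$, and we call it a *tube*. The *backward error* is defined by reflection. It bounds from below the velocities of all paths into $z$, and it provides a tube into $z$.

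We often use the following argument, which we call *steering*. Let a path $P$ of length $m$ end at $(x,v)$, and let $y\ge1$. Let $e,e'$ bound the backward errors at $(x,v)$ and $(x-y,v')$, and suppose

$$v-v'\ge y/m+e+e'+3\gamma/m.\tag{2.4}$$

By (2.3), the tube into $(x-y,v')$ starts above $P$ and ends below it. Splicing connects the start of $P$ to $(x-y,v')$.

There is also a forward version. If $P$ starts at $(x,v)$ and $v'-v$ satisfies the same lower bound with forward errors, then the end of $P$ is reachable from position $x-y$ with initial velocity at most $v'$.

**Lemma 2.5.** *Let $|J|\le n$, $a_n\le a\le n^2$ and $D\ge2$. Consider the window of states, at times in $J$, within $Dna$ of a line of slope $w$ and with $|v-w|\le Da$. Assume it lies in $\{|x|\le n^{1.005}a,\ |v|\le n^{0.005}a\}$. The probability that some error in the window exceeds $ta$ is at most $CD^Ce^{-ct}$.*

*Proof.* By reflection it suffices to treat forward errors. For $t\ge\log^2n$, use Lemma 2.4 and a union bound over at most $n^C$ states. For smaller $t$ we may assume (2.3). Write $e_m(z)$ for the error over the next $m$ steps, cut off at the end of $J$.

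Let $h\le m$ be large and $E\ge100\gamma/h$. Take a net of states with spacing $h/2$ in time, $hE/10$ in position and $E/10$ in velocity. Suppose $e_h\le E$ at $z=(x,v)$ and at the net states chosen below.

For the gain part, go to the last net time no later than $z$. Choose a net state $z'$ of velocity about $v+20E$ whose straight line passes about $2hE$ below $z$. A tube from $z'$ is below any path from $z$ one step after that path starts, and it is above that path $h$ steps after $z'$. By splicing, the gain part of $e_m(z)$ is at most $21E$ plus that of $e_{2m}(z')$.

For the loss part, go to the next net time. Choose $z'$ of velocity about $v-20E$ lying about $2hE$ above the straight line of $z$. A tube from $z$ overtakes every path from $z'$ within $h$ steps. So the loss part of $e_m(z)$ is at most $21E$ plus that of $e_{2m}(z')$.

Now set $m_j=\eta^jn$ and $E_j=\eta^{0.2j}ta$, with $21\eta^{0.2}\le1/2$. Stop at the first $m_j\le n^{0.96}$, where we use all states as the net. We get $e_{m_j}\le E_j$ by downward induction, provided the net errors at each level $j$ are at most $E_j/2$. The induction enlarges $D$ to at most $C(D+t)$. The net at level $j$ has at most $(CD\eta^{-j})^C$ points. By Lemma 2.4, each fails with probability at most $C\exp(-ct\eta^{-0.2j})$. Sum over $j$. ∎

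For $w\ge1$ let $B_w=\{0\le x<nw,\ v\le w\}$. The *size* of a path is the least integer $s\ge1$ with $|v_l|\le sw$ throughout. Let $G_s$ be the largest increase of velocity, between any two times, along paths from $B_w$ of length at most $n$ and size at most $s$. For $w\ge a_n$,

$$\mathbf P(G_s>ta_n)\le C(sw/a_n)^Ce^{-ct}.\tag{2.5}$$

If $sw/a_n\le n^{0.001}$ and $t\le\log^2n$, this follows from (2.3) and Lemma 2.5. Otherwise apply Lemma 2.4 at every state on these paths. Those states are determined by the past and lie between two trajectories, so their expected number is at most $C(nsw)^3$.

Consider separately whether the extreme velocity of a path is positive or negative. In both cases,

$$\text{a path from }B_w\text{ of size }s\text{ has final velocity at most }(4-s)w+2G_s.\tag{2.6}$$

With $w=Ha_n$ and $H\ge1$, summing (2.5) over $s$ now gives

$$\mathbf P\big(\text{some path from }B_w\text{ of length}\le n\text{ and size}>20\text{ ends with velocity}\ge-w\big)\le Ce^{-cH}.\tag{2.7}$$

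**Lemma 2.6.** *There is $\delta>0$ with the following property. Call $m$ a gain scale if $\mathbf P(\bar X_m\ge\delta a_m)\ge\delta$. For every large record $n$ there is a gain scale $m\in[\delta n,n]$ with $a_m\ge\delta a_n$.*

*Proof.* **Step 1.** Suppose $w$ is such that

$$\mathbf P(G_s>tw)\le C_0s^{C_0}e^{-20t}\qquad\text{for all }s,t\ge1.$$

Constants in this step depend on $C_0$. Let $Y_s$ be the largest final velocity of a path from $B_w$ of length $n$ and size $s$, with $Y_s=-\infty$ if there is none.

The endpoints of these paths lie between two trajectories, whose gap is a critical branching process with immigration. So they are covered by $K_s$ translates of $B_w$ with top velocity $Y_s$, where $\mathbf EK_s^2\le Cs^2$. Shearing and induction give $\mathbf Ee^{\bar X_{jn}/w}\le CZ^j$, where by (2.6) and Hölder's inequality

$$Z:=C\sum_s\mathbf E\big[K_se^{Y_s/w}\big]\le C\sum_ss^Ce^{-s}\,\mathbf P(Y_s>-\infty)^{1/4}\le C.$$

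On the other hand $Z\ge1$, by Jensen's inequality and $\mathbf E\bar X_{jn}=o(j)$. Hence, with probability at least $c$, some path from $B_w$ of length $n$ has size at most $C$.

**Step 2.** By (2.5), Step 1 applies with $w=C_1a_n$ for a large constant $C_1$. Shearing gives

$$\mathbf Ee^{\bar X_{m+m'}/w}\ge\mathbf Ee^{\bar X_m/w}\,\mathbf Ee^{\bar X_{m'}/w},$$

and the last factor is at least $c$ for $m'\le n$. So $\mathbf Ee^{\bar X_m/w}\le C^{m/n+1}$ for all $m$. Take $n=m/R$ with $R$ a large constant and use $a_n\le R^{-0.4}a_m$. We obtain $\mathbf Ee^{L\bar X_m^+/a_m}\le C(L)$ for each $L$ and all large $m$.

**Step 3.** Let $n$ be a large record and $\xi$ a small constant. Suppose $g_m\le\xi^{0.4}a_n$ for all $m\le n$. Put $h=\xi n$ and $a'=\xi^{0.4}a_n\ge a_h$.

Repeat the stopping argument of Lemma 2.4, continuing only to the next multiple of $h$. It shows that the gain from a given state exceeds $ta'$ with probability at most $C\xi^{-1}e^{-ct}$. Now use the net argument for gains from Lemma 2.5, with this $h$ and with $E=ta'$. Lemma 2.5 itself controls $e_h$. With $w=\xi^{0.2}a_n$, the proof of (2.5) yields

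$$\mathbf P(G_s>ta')\le C(s/\xi)^Ce^{-ct}.$$

So for small $\xi$, Step 1 applies with $C_0$ independent of $\xi$. With probability at least $c$, some path from $B_w$ has size at most $C$.

Put $h'=\xi^{0.1}n$ and $b=C'(nw/h'+a_{h'})$, with $C'$ a large constant. Except with probability $c/2$, a tube from $(-nw,b)$ overtakes that path within $h'$ steps. After splicing, some path from this fixed state stays within $2b$ of its initial velocity with probability at least $c/3$. By (2.2), $b_n\le Cb\le C\xi^{0.04}a_n$. Both $b_n$ and $g_n$ are then smaller than $a_n$, a contradiction.

Thus $g_m>\xi^{0.4}a_n$ for some $m\le n$, and necessarily $m\ge\xi n$. So $\mathbf E\exp(\bar X_m^+/(\xi^{0.4}a_m))>2$. By Step 2 the second moment of this variable is bounded, and the Paley–Zygmund inequality finishes the proof. ∎

### 2.3. A variance bound

Fix a large $k$ and let $N$ be much larger, so that $\gamma=N^{0.85}a_N$ is negligible. Split $[0,N]$ into $k$ blocks of length about $\ell=\lceil N/k\rceil$. Start at $(x_0,0)$ with $x_0=k^2Na_N$, and put

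$$\mathcal W=\{|v|\le ka_N,\ |x-x_0|\le kNa_N\}.$$

Paths in $\mathcal W$ are nonnegative, so forward and backward estimates both apply to them.

At the end of block $i$, let $A_i$ be the set of reachable states. Call a path leading to one of them a *first half*. Call a path from that time to time $N$ with nonnegative final velocity a *second half*. Let $-\beta_i(x)$ be the least initial velocity of a second half from position $x$, with $\beta_k=0$.

Let $A$ be any fixed set of states that is closed under lowering velocities. Shearing by a constant velocity shows that

$$\max_{(x,v)\in A}\big(v+\beta_i(x)\big)\text{ has the law of the largest velocity reachable from }A\text{ at time }N.\tag{2.8}$$

Let $Z_i$ be this maximum for $A=A_i$. Choose, by a fixed rule, an *optimal pair* of halves attaining it.

Call a path *confined* if $|v|\le k^{0.02}a_N$ and $|x-x_0|\le2k^{0.02}Na_N$ throughout. With probability at least $1-k^{-10}$, either $Z_i\le-a_N$ or both halves are confined. To see this, put $H=k^{0.01}$. Each of the following holds with probability $1-Ce^{-cH}$.

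- By Lemma 2.4, no first half exceeds velocity $Ha_N$.
- By (2.8) and (2.7), no first half that drops below velocity $-21Ha_N$ ends at a state with $v+\beta_i(x)\ge-a_N$.
- Given these, the optimal second half starts within $22HNa_N$ of $x_0$ with velocity at most $2Ha_N$. So (2.7), with $50H$ in place of $H$, confines it.

Set $h=10k^{0.02}\ell a_N$ and $I_s=[(s-1)h,(s+2)h)$. Condition on the first $i$ blocks. Let $p_s$ be the conditional probability that $Z_i>-a_N$, the optimal pair is confined, and its halves meet at a position in $I_s$. Then $\sum_sp_s\le3$. Put $\pi_i=\max_sp_s$.

**Proposition 2.7.** *If $k$ is large and $N\ge N_0(k)$ is a gain scale, then*

$$a_N^2\le Ca_\ell^2\,(\log k)^2\sum_{i=1}^k\mathbf E\pi_i.$$

*Proof.* Let $f$ truncate to $[-a_N,a_N]$, and let $F=f(Z_k)$. We have $\mathbf E\bar X_N\le0$ and $\mathbf E\bar X_N^+\ge\delta^2a_N$. Together with the lower tail in Lemma 2.4, these give $\mathbf P(\bar X_N\le0)\ge c$. Hence $\operatorname{Var}F\ge ca_N^2$.

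By (2.8), the conditional expectation of $F$ given the first $i$ blocks is $F_i=\mathbf E_\beta f(Z_i)$. Here $\mathbf E_\beta$ averages over the later blocks.

Cut block $i$ into strips by the zero-velocity trajectories that start at multiples of $h$. We may generate the strips from independent infinite arrays of rows, each strip using at each time as many rows as its current width. Treat all strips below $0$ as one variable, and likewise all strips above $2x_0$. This leaves at most $k^3$ variables.

A superscript $s$ denotes resampling the strip that starts at $[sh,(s+1)h)$. Resampling leaves lower strips unchanged. It translates higher strips, preserving their paths, initial states and velocities.

Put $e=C\max(a_\ell,a_N/k)\log k$, $\ell'=k^{-20}N$ and $e'=k^{-5}a_N$. By Lemma 2.5, the following hold except with probability $Ck^{-10}$, both before and after resampling:

- (2.3) and the confinement statement;
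- errors in $\mathcal W$ are at most $e$ on blocks $i$ and $i+1$;
- errors in $\mathcal W$ are at most $e'$ on the two intervals of length $\ell'$ adjacent to the end of block $i$.

Assume these hold and $Z_i>-a_N$. Let the optimal first half $P$ end at $(x,v)$.

If $x\notin I_s$, then $P$ avoids the resampled strip. It survives with endpoint $(x+\Delta,v)$, where $|\Delta|\le2\gamma$. If $\Delta>0$, steer it back to $x$ over the last $\ell'$ steps. If $\Delta<0$, steer the second half over its first $\ell'$ steps. Either way $Z_i^s\ge Z_i-Ce'$.

If $x\in I_s$, work in the resampled block. Take a tube from the state at which $P$ enters the block, and a tube into $(x-3\ell e,v-6e)$. The velocities of $P$ in the block are at least $v-e$ and at most its entry velocity plus $e$. So the first tube starts below the second and ends above it, and we splice them. Steering the second half costs a further $Ce$. Thus $Z_i^s\ge Z_i-Ce$.

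Therefore

$$(F_i-F_i^s)_+\le Cep_s+Ce'+2a_N\mathbf P_\beta(\text{failure}).$$

Apply the Efron–Stein inequality within each block and sum the martingale increments. This gives $\operatorname{Var}F\le Ce^2\sum_i\mathbf E\pi_i+Ca_N^2/k$. The terms involving $a_N/k$ are absorbed by the lower bound on $\operatorname{Var}F$. ∎

**Corollary 2.8.** *For $m\le n$ we have $a_n\le C(n/m)^{0.51}a_m$.*

*Proof.* Use $\pi_i\le1$ and Lemma 2.6. For a suitable fixed $k$, every large record $n$ satisfies $a_n\le k^{0.505}a_{\lceil n/k\rceil}$. Between records, $a_n$ is proportional to $n^{0.4}$, which is its slowest possible growth. So the same bound, with an extra factor $2$, holds for all large $n$. Iterate it. ∎

### 2.4. Delocalization

We now show that $\pi_i$ is small. The first half can be steered cheaply to lower positions. At each of many scales, the second half has a fixed chance of offering a much better continuation from such a position.

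Keep the setting of Section 2.3. Given a line $\mathcal L$ of slope $w$ and a state $z=(x,v)$ at time $l$, put

$$d_m(z)=\frac{|v-w|+|x-\mathcal L(l)|/m}{a_m}.$$

An interval of length $m\ge N/k$ is *$T$-regular* about $\mathcal L$ if both errors at every $z\in\mathcal W$ are at most $a_m(T+d_m(z)^{0.1})$. Summing Lemma 2.5 over dyadic $D$ shows that this fails with probability at most $Ce^{-cT}$.

Put $m_0=k^{-1/2}N$. Split an interval into *pieces* by repeatedly removing the first half of what remains. Stop when the remainder is shorter than $2m_0$, and make it the last piece. Call the interval *$T$-tame* if its $i$th piece is $T2^{i/10}$-regular for every $i\ge0$.

**Lemma 2.9.** *Assume (2.3), and let an interval of length $m$ be $T$-tame, where $1\le T\le k^{0.1}$. Let $z$ satisfy $|v|\le\sqrt k\,a_N$ and $|x-x_0|\le\sqrt k\,Na_N$, and let $\mathcal L$ satisfy the same bounds. Counting only paths in $\mathcal W$, both errors at $z$ are at most $Ca_m(T+d_m(z)^{0.1})$.*

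*Proof.* By Corollary 2.8 and the definition of $a_m$, the error at a state $z'$ on the $i$th piece is at most $C2^{-0.2i}a_m(T+d_m(z')^{0.1})$. Consider a path from $z$ whose velocity deviates from $v$ by at most $\Delta a_m$. Its states have $d_m\le2d_m(z)+2\Delta+1$. So the errors along it sum to at most

$$\Theta=Ca_m\big(T+(d_m(z)+\Delta)^{0.1}\big).$$

This is sublinear in $\Delta$, so concatenating tubes gives the loss part. For the gain part, take $\Delta a_m$ to be the maximal deviation. As in (2.6), the net gain is at most $2\Theta-\Delta a_m$, and we maximize over $\Delta$. Backward errors are treated in the same way. ∎

Let block $i$ end at a time $j$ with $k^{-0.1}N\le j\le N-k^{-0.1}N$.

**Lemma 2.10.** *Fix $T\ge1$ and let $k$ be large. With probability at least $1-2/k$, the following holds for every endpoint $(x,v)$ of a confined first half. For all but $C(\log k)/T$ of the scales $m=2^nm_0\le k^{-0.1}N$,*

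$$(x-y,\ v-2y/m-CTa_m)\in A_i\qquad\text{for }1\le y\le k^{0.1}ma_N.$$

*Proof.* The intervals $[j-m,j]$ share the same $O(\log k)$ pieces. For a fixed line, their least regularity constants $T_l$ are independent and have exponential tails.

Take a net of $k^C$ lines, with spacing $a_{m_0}$ in slope and $m_0a_{m_0}$ in position at time $j$. With probability at least $1-1/k$, every one of them has $\sum_lT_l\le C\log k$. Piece $l$ prevents $T$-tameness for at most $CT_l/T$ scales.

At all other scales, use the net line nearest to $(x,v)$. Lemma 2.9 then verifies the steering condition (2.4). ∎

**Proposition 2.11.** *There is $c_1>0$ such that, if $k$ is large, $N\ge N_0(k)$, and $a_m\le\delta^{-1}(m/N)^{0.49}a_N$ for all $m\le N$, then $\sum_i\mathbf E\pi_i\le k^{1-c_1}$.*

*Proof.* **Step 1: the scales.** Between $k^{-0.4}N$ and $k^{-0.2}N$, the sequence $a_m$ grows by a factor of at least $ck^{0.094}$, by the hypothesis and Corollary 2.8. Without records it would grow by $k^{0.08}$. Each dyadic interval contributes a bounded factor, so at least $c\log k$ dyadic intervals contain a record. By Lemma 2.6, at least $c\log k$ dyadic intervals in $[\delta k^{-0.4}N,k^{-0.2}N]$ contain a gain scale.

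Choose a constant $T$ so that the exceptions in Lemma 2.10 are a small fraction of this number. Then choose a large constant $K$.

Condition on a past that satisfies Lemma 2.10, and fix $I=I_s$. Let $(x_I,v_I)$ be an endpoint in $I$ of a confined first half, with maximal velocity. If there is none, then $p_s=0$. Call one of our gain scales $r$ *admissible* if the scale $m=2^nm_0\in[K^{1.8}r,2K^{1.8}r)$ is not exceptional for $(x_I,v_I)$. At least $c\log k$ dyadic intervals contain an admissible scale.

Let $-\beta_I$ be the least initial velocity of a confined second half starting in $I$. On the event defining $p_s$ we have $Z_i\le v_I+\beta_I$. Hence, for each admissible $r$ and all $y$ in the range of Lemma 2.10,

$$\beta_i(x_I-y)\le\beta_I+2y/m+CTa_m.\tag{2.9}$$

It remains to show that (2.9) is unlikely to hold for all admissible $r$.

Reflect the sites beyond $j$. Second halves now *end* at time $0$, and their final velocities play the role of $\beta_i$. Measure positions from $x_I$.

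**Step 2: one trial.** Fix an admissible $r$. Use $r$, $a_r$ and $ra_r$ as units of time, velocity and position. Then $|I|\le1$. Rounding, $\gamma$, and the change of position caused by reflection all tend to $0$ as $N\to\infty$. Put

$$L=K^{1.7},\qquad\mu=K^{-1.75},\qquad Y=K^{2.6}.$$

Let $A$ consist of the states at time $-L$ reached by reflected second halves that are confined up to that time, together with all their lowerings. Define

$$w=\max\{v+\mu(x+Lv):(x,v)\in A,\ x+Lv\le0\}.$$

If $w<-2k^{0.02}a_N$, no confined path ends in $I$, and we declare the trial a success. Otherwise, measure states relative to the line of slope $w$ through the origin. Since velocities can be lowered, the definition of $w$ gives

$$v\le\mu|x|\qquad\text{for }(x,v)\in A\text{ with }x\le-1.\tag{2.10}$$

The maximizer has the form $(-y-L\mu y,\ \mu y)$, with $0\le\mu y\le3k^{0.02}a_N$. We now impose five conditions, using Corollary 2.8 to express the error bounds in our units.

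**(E1)** The interval $[-L,-K-1]$ is $C$-regular. Its errors are then at most $K^{0.89}+K^{-0.1}(|v|+|x|/L)$.

Given (E1), lower the maximizer's velocity by $10K^{0.9}$ and follow a tube. At time $-K-1$ this reaches a state $z_1$ with position in $[-2y-11Y,\,-y/2-8Y]$ and velocity in $[0.9\mu y-11K^{0.9},\,1.1\mu y]$. Define the *cut* to be the trajectory of relative velocity zero that starts at position $-3Y$ at that time.

**(E2)** Some path from $z_1$ to time $-1$ uses only rows below the cut, keeps its velocity within $CK$ of that of $z_1$, and gains at least $0.9\delta K$.

**(E3)** On $[-K-1,-1]$, no path that starts in $\{|x|\le Y,\ |v|\le K^{1.6}\}$ and uses no row below the cut gains more than $K^{0.6}$.

**(E4)** The interval $[-K-1,-1]$ is $K^{1.05}$-regular. Its errors are then at most $K^{1.57}+(|v|+|x|/K)/10$.

**(E5)** The interval $[-1,0]$ is $C$-tame. Its errors are then at most $C+C(|v|+|x|)^{0.1}$.

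With large enough constants, each of (E1) and (E5) has conditional probability at least $1/2$.

Since $r$ is a gain scale, (2.7) shows that a unit interval allows a gain of $\delta-o(1)$, with bounded velocity range, with probability at least $\delta/2$. Concatenating $K$ such paths keeps us below the cut by (2.3). So (E2) has probability at least $(\delta/2)^K-o(1)$.

By shearing, (E3) is independent of (E2). It has probability at least $1/2$ by Lemma 2.5. Finally, (E4) fails with probability at most $Ce^{-cK^{1.05}}$, which is much smaller than $(\delta/2)^K$. So all five conditions hold with probability at least some $q=q(K)>0$, whatever happened before time $-L$.

**Step 3: a successful trial violates (2.9).** We first claim that a confined path has

$$v\le K^{0.9}+2|x|/L\qquad\text{at time }-K-1.\tag{2.11}$$

If not, lower $v$ to this value. Its backward error is at most $v/10$. So the state $(x',v')$ at time $-L$ has $v'\ge0.9v$ and $x'\le-0.3vL$. By (2.10), $|x'|\ge0.9K^{0.05}vL$. The forward bound in (E1) now keeps all velocities below $|x'|/(2L)$. Thus $|x|\ge|x'|/3$, contradicting $|x|\le vL/2$.

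Next suppose that a confined path ends in $I$ with velocity at least $K^{0.95}$. Lower its final velocity to that value. Let $(x_1,v_1)$ and $(x_2,v_2)$ be its states at times $-K-1$ and $-1$. By (E5),

$$v_2\ge K^{0.95}/2\qquad\text{and}\qquad-2v_2\le x_2\le0.$$

By (2.11) and (E4), its velocities on $[-K-1,-1]$ are at most $2K^{1.57}+|x_1|/(5K)$. If $x_1<-Y$, this forces $x_2<-2v_2$. So $x_1\ge-Y$.

The backward bound in (E4) shows that the same velocities are at least $-K^{1.57}$. Hence $x_1\le Y$, and the path stays above $-2Y$. Now (2.11) and (E3) give $v_2\le3K^{0.9}+K^{0.6}$, a contradiction. Thus $\beta_I\le K^{0.95}$ in our frame.

On the other hand, extend the path in (E2) by a tube from (E5). It ends at a position $-y'$ with $Y\le y'\le3y+12Y$, and with velocity at least $0.8\mu y+\delta K/2$. But

$$2y'/m+CTa_m\le6K^{-0.05}\mu y+24K^{0.8}+CTK^{0.92}.$$

For large $K$, (2.9) fails at $y'$.

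**Step 4: repeated trials.** Begin with the largest admissible scale and reveal the stacks in time order. Check (E5) piece by piece, and stop the trial at the first failure. Then start a new trial at the largest admissible scale $r'$ for which the last $Lr'$ steps are still unrevealed.

The $l$th piece fails with probability at most $C\exp(-c2^{l/10})$. So the number of dyadic intervals of scales used up by a failed trial has an exponential tail, uniformly in the past. Each trial succeeds with conditional probability at least $q$, and $c\log k$ dyadic intervals are available. Hence some trial succeeds except with probability $k^{-c}$.

This gives $\mathbf E\pi_i\le Ck^{-c}$ for the blocks considered. There are only $O(k^{0.9})$ other blocks. ∎

*Proof of Proposition 2.3.* Take $20\epsilon=\min(0.01,c_1/4)$ and $\chi=1/2-20\epsilon$. Suppose $a_n/n^\chi$ is unbounded. Then there are arbitrarily large $n$ with $a_m\le(m/n)^\chi a_n$ for all $m\le n$, and these are records.

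Lemma 2.6 gives arbitrarily large gain scales $N$ with $a_m\le\delta^{-1}(m/N)^\chi a_N$ for all $m\le N$. Propositions 2.7 and 2.11 yield $1\le Ck^{40\epsilon-c_1}(\log k)^2$, which is false for large $k$. ∎

### 2.5. How an avalanche ends

Return to general $\sigma$. By Lemma 2.4 and Proposition 2.3, the following holds w.o.p. from any given state.

**(F)** Over $n$ steps, no path gains more than $n^{1/2-10\epsilon}$ in normalized velocity, and some path never loses more than that.

Write $W_j=\sum_{l=1}^j(\rho_*-\sigma_l)$, so that $v_j=\bar v_j+W_j$.

**Lemma 2.12.** *Suppose $\sum_{j<n}W_j\le-n^{1.9}$ and $\max_{j\le n}|W_j|\le2n$. Then w.o.p. no nonnegative path of length $n$ starts at a given state with $|x|,|v|\le\sqrt n$.*

*Proof.* By (F), every such path lies below the trajectory with velocities $\lceil W_j+3\sqrt n\rceil$. By Lemma 2.2, that trajectory w.o.p. ends below $-n^{1.9}+Cn^{1.6}$. ∎

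**Lemma 2.13.** *Let $n\le\infty$. Suppose $W_j>0$ for $1\le j\le n$, and $W_j\ge j^{1/2-\epsilon}$ for $j_0\le j\le n$. With probability at least $c(j_0)>0$, some path from $(0,0)$ has $v_j\ge W_j/2$ for all $j\le n$. Such a path is nonnegative.*

*Proof.* Take $j_1\ge j_0$ large. With positive probability the first $j_1$ steps all use marked vertices, which gives $v_j\ge W_j$ up to time $j_1$. Then apply (F) on successive dyadic intervals. With conditional probability at least $1/2$, the loss by time $j$ is at most $Cj^{1/2-10\epsilon}\le W_j/2$ for all $j>j_1$. ∎

We can now identify $\rho_*$. Start from i.i.d. Poisson($\rho$) active particles. If $\rho$ is slightly above $\rho_*$, Lemma 2.12 rules out infinite nonnegative paths, so by (O1) the system stays active. If $\rho<\rho_*$, then with positive probability the origin is vacant and Lemma 2.13 provides infinite paths on both sides. By (O2) the system then fixates. Therefore $\rho_*=\rho_c$.

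We need one fact about a nondegenerate centered random walk $W$ with bounded steps. For a large constant $j_0$,

$$\mathbf P\big(W_j>0\text{ for }1\le j\le n,\ \ W_j\ge j^{1/2-\epsilon}\text{ for }j_0\le j\le n\big)\ge cn^{-1/2}.\tag{2.12}$$

Indeed, the walk stays positive for $4n$ steps with probability of order $n^{-1/2}$. From height $x$, it stays positive for $n$ steps with probability at most $C(1+x)n^{-1/2}$. So staying positive for $4n$ steps while first violating the second condition during $[2^i,2^{i+1})$ has probability at most $C2^{-i\epsilon}n^{-1/2}$. Sum over $2^{i+1}\ge j_0$.

**Proposition 2.14.** *Let $I=[a,b]\cap\mathbb Z$ contain $0$ and $k$ other sites. Let $\mathcal D_I$ be the event that the visited set equals $I$ at some time and $\sum_{x\in I\setminus\{0\}}(\sigma_x-\rho_c)\le-k^{1/2-\epsilon}$. Then $\mathbf P_{\rho_c}(\mathcal D_I)\le Ce^{-k^c}$.*

*Proof.* Put $S(z)=\sum_{y=a}^z(\sigma_y-\rho_c)$ for $a-1\le z\le b$. Let $S[x,z]$ be the average of $S(x),\dots,S(z)$, and set

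$$\underline S(z)=\min_{x\le z}S[x,z],\qquad\overline S(z)=\max_{x\ge z}S[z,x].$$

Call $z$ a *stop* if $\underline S(z)=S(z)$. Since $\underline S(z)\ge\min(\underline S(z-1),S(z))$, the function $\underline S$ decreases only at stops, and by at most $1$ each time.

Consider the least concave majorant of the partial sums of $S$, and its linear piece containing the term $S(0)$. That piece gives points $x'\le0\le z'$ with $\underline S(z')\ge\overline S(x')$. Hence

$$\big(\underline S(z')-\underline S(b)\big)+\big(\overline S(a-1)-\overline S(x')\big)\ge-S(b).$$

On $\mathcal D_I$, one of the two terms is at least $k^{1/2-\epsilon}/3$. We treat the first term; the second is its reflection. In this case the values of $S$ at stops in $[0,b]$ fill an interval of that length, with gaps at most $1$.

Let $m=k^{1-10\epsilon}$. W.o.p., $S$ varies by at most $k^{1/2-4\epsilon}$ over any $m+1$ consecutive sites, and by at most $k^{0.505}$ over $I$. Choosing stops greedily from the left, we obtain $ck^{3\epsilon}$ stops in $[0,b-m)$ that are more than $m$ apart. They are stopping times for the left-to-right filtration.

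Put $V=k^{1/2-7\epsilon}$. Say there is a *trap* after $z$ if, for some $z''\in(z,z+m]$, a nonnegative reflected path runs from the state $(0,0)$ at time $z''$ to time $z$ and ends with velocity at least $V$. This event depends only on the $m$ sites after $z$.

A trap has probability at least $c$. To see this, count the $z''\in(z+m/2,z+m]$ from which the leftward walk, run as far as $z$, satisfies the event in (2.12). The count has mean at least $c\sqrt m$. Two points at distance $d$ both qualify with probability at most $C(md)^{-1/2}$, so the second moment is at most $Cm$. Thus some point qualifies with probability at least $c$, and Lemma 2.13 applies to it.

It follows that w.o.p. one of our stops $z$ is followed by a trap. Lower the trap's final velocity to $V$ and continue leftwards using (F). The velocity at time $y$ is then at least $\lceil V/2+S(y)-S(z)\rceil$. Because $z$ is a stop, the first $j$ of these lower bounds sum to at least $jV/2$. By Lemma 2.2, the corresponding trajectory from $0$ is at least $jV/2-jk^{0.27}>0$ after $j$ steps. So the path is nonnegative across all of $[a,z'']$. These last estimates hold w.o.p. for each fixed $z$, and we take a union bound over $z$.

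The path prescribes no jump from $z''$ to $z''+1\in I$. By (O2), the avalanche cannot visit $z''+1$ before it leaves $I$. Thus $\mathcal D_I$ fails. ∎

On $\{\tau<\infty\}$, let $M=\sum(\sigma_x-\rho_c)$, summed over the visited sites $x\ne0$.

**Proposition 2.15.** *Uniformly in $\rho\in(0,1)$,*

$$\mathbf P_\rho\big(\tau=k,\ |M|>k^{1/2-\epsilon}\big)\le Ce^{-k^c}.$$

*Moreover, there is $c'>0$ such that $\mathbf P_\rho(\tau\ge k)\le Ce^{-k^c}$ whenever $\rho\le\rho_c-k^{-1/2+c'}$.*

*Proof.* If $\tau=k$, then (O1) gives a path from $(0,0)$ to $(0,0)$ across the visited interval. It gains $M+1-\rho_c$ in normalized velocity. So (F) and a union bound over $k+1$ intervals handle $M>k^{1/2-\epsilon}$. This bound holds for every deterministic initial configuration.

For $M<-k^{1/2-\epsilon}$, we bound $\mathbf P_\rho(\mathcal D_I)$. If $\rho\ge\rho_c$, the likelihood ratio on $I$ is at most $1$ on $\mathcal D_I$. If $|\rho-\rho_c|\le k^{-1/2+c'}$, its second moment is at most $\exp(Ck^{2c'})$. For small $c'$, Cauchy–Schwarz and Proposition 2.14 then give the bound.

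Finally, at $\rho'=\rho_c-k^{-1/2+c'}$, the deficit condition in $\mathcal D_I$ holds w.o.p. for all $k+1$ intervals. So $\mathbf P_{\rho'}(\tau\ge k)\le Ce^{-k^c}$. Monotonicity extends this to $\rho\le\rho'$. ∎

### 2.6. Proofs of the theorems

*Proof of Theorem 1.1.* A finite avalanche fixates. If $\tau=\infty$ and the system fixates, then (O1) gives an infinite nonnegative path along a half-line. For $\rho>\rho_c$, Lemma 2.12 excludes this a.s. For $\rho\le\rho_c$ we will see that $\tau<\infty$ a.s. So $\theta(\rho)=\mathbf P_\rho(\tau=\infty)$.

Define

$$\Lambda(t)=\log\mathbf E_{\rho_c}e^{t(\sigma_1-\rho_c)},\qquad\rho(t)=\rho_c+\Lambda'(t),\qquad L_t=e^{tM-\tau\Lambda(t)}.$$

Then $\Lambda(t)\sim\varsigma^2t^2/2$ and $\rho(t)-\rho_c\sim\varsigma^2t$. Write $\mathbf E$ for expectation under $\mathbf P_{\rho_c}$ restricted to $\{\tau<\infty\}$.

Whether the final visited set equals a given interval depends on the configuration only through that interval. Hence $L_t$ is the likelihood ratio of $(\tau,M)$, and

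$$\mathbf P_{\rho(t)}(\tau<\infty)=\mathbf EL_t.\tag{2.13}$$

By Proposition 2.15, this equals $1$ for $t<0$.

On $\{|M|\le\tau^{1/2-\epsilon}\}$ we have $L_t\le Ce^{-\tau\Lambda(t)/2}$ for small $|t|$. On the complement, the contribution of $\{\tau=k\}$ to $\mathbf E[(1+|M|)L_t]$ is at most $Cke^{-k^c}$, uniformly in $t$. These two bounds justify all the limits below.

Letting $t\uparrow0$ in (2.13) gives $\mathbf P_{\rho_c}(\tau<\infty)=1$. So $\theta(\rho_c)=0$.

Next use $|L_t-e^{-\tau\Lambda(t)}|\le|tM|(L_t+e^{-\tau\Lambda(t)})$ with $t<0$ and $s=\Lambda(t)$. We get

$$1-\mathbf Ee^{-s\tau}\le C\sqrt s\,\big(1+\mathbf E[\tau^{1/2-\epsilon}e^{-s\tau/2}]\big).$$

If $\mathbf P_{\rho_c}(\tau>n)\le Cn^{-b}$ with $0\le b<1/2-\epsilon$, this improves the exponent to $b+\epsilon$. Iterating from $b=0$, and decreasing $b$ slightly if equality occurs, we obtain $\mathbf E\tau^{1/2-\epsilon}<\infty$. Hence $\mathbf E|M|<\infty$.

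Set $\kappa=-\mathbf EM$. By dominated convergence,

$$\mathbf EL_t-\mathbf Ee^{-\tau\Lambda(t)}=-\kappa t+o(t)\qquad(t\to0).\tag{2.14}$$

For $t<0$, this says that

$$1-\mathbf Ee^{-s\tau}=\big(\kappa\sqrt2/\varsigma+o(1)\big)\sqrt s\qquad(s\downarrow0).\tag{2.15}$$

To prove $\kappa>0$, it now suffices to show $\mathbf P_{\rho_c}(\tau>n)\ge cn^{-1/2}$. With positive probability, the sites $1,\dots,k_0$ are occupied and the first particle walks to $k_0$ and back before anything else happens. Condition on this event; the unused instructions are then fresh.

Let $M_k$ be the sum of $\sigma_x-\rho_c$ over the first $k$ visited sites $x\ne0$, continued by independent steps after the avalanche ends. It is a centered random walk started from $M_{k_0}=(1-\rho_c)k_0$. By (2.12), the event

$$\mathcal A=\{M_k>k^{1/2-\epsilon}\text{ for }k_0\le k\le n\}$$

has probability at least $cn^{-1/2}$, uniformly in large $k_0$. By the first part of the proof of Proposition 2.15 and the Markov property,

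$$\mathbf P(\mathcal A,\ \tau\le n)\le\sum_{k=k_0}^nCe^{-k^c}\,k\,(n-k+1)^{-1/2}.$$

For large $k_0$ this is at most half of that lower bound. Thus $\kappa>0$.

Part (a) follows from (2.15) and Karamata's Tauberian theorem [5, Chapter XIII]. For $t>0$, equations (2.13)–(2.15) give $\theta(\rho(t))\sim2\kappa t$, which is (b). Finally, differentiating $\mathbf EL_t=1$ for $t<0$ gives

$$(\rho(t)-\rho_c)\,\mathbf E_{\rho(t)}\tau=\mathbf E[ML_t].$$

The right side tends to $-\kappa$ as $t\uparrow0$, which proves (c). ∎

*Proof of Theorem 1.2.* We hide the missing mass in large holes, so that the density looks supercritical at every scale from a typical point.

Let $\omega$ be a uniform $2$-adic integer and $h_l=\lceil2^l/l^2\rceil$. For $l\ge l_0$, place a *hole of level $l$* on $[x,x+h_l)$ whenever $x+\omega$ has $2$-adic valuation exactly $l$. Let $d_i$ be the density of sites outside all holes of level at most $i$.

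Choose $l_0$ so that $d_\infty>\rho_c$ and $\sum_{l\ge l_0}h_l2^{-l}\le1/2$. Holes of lower level then cover at most half of any hole. Hence $d_i-d_\infty\ge c/i$.

At each site outside the holes, independently place a sleeping particle with probability $\rho_c/d_\infty$. This configuration has density $\rho_c$. It is ergodic, being a factor of the product of an ergodic rotation and an i.i.d. sequence.

Let $2^{i-1}<k\le2^i$, and call a hole *large* if its level is at least $i+2$. Consider a subinterval of $[-k,k]$ of length $j$ that meets no large hole. Put $i'=i-\lceil2\log_2i\rceil$. The holes of level at most $i'$ are periodic with period $2^{i'+1}=O(k/i^2)$. Those of levels $i'+1,\dots,i+1$ cover $O(k(\log i)/i^2)$ sites of the subinterval.

Almost surely, for all large $k$, the random placement changes all interval counts in $[-k,k]$ by at most $k^{0.6}$. So the subinterval contains at least

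$$\rho_cj+cj/i-Ck(\log i)/i^2$$

particles. Consequently Lemma 2.12 applies, in either direction, to every subinterval of $[-k,k]$ of length between $k/4$ and $k$ that meets no large hole.

By Borel–Cantelli, a.s. for all large $l$ the origin is at distance at least $3h_l$ from every hole of level $l$. Let $I\ni0$ be an interval of $k$ sites, with $k$ large. Every large hole that meets $I$ then has length at most $k/3$. The starting points of large holes are congruent modulo $2^{i+2}$, so at most one such hole meets $I$. One of the two end thirds of $I$ therefore avoids it.

If the final visited set were $I$, then (O1) would give a nonnegative path from $(0,0)$ across that end third. By Lemma 2.12, this has probability at most $Ce^{-k^c}$ given the configuration.

Now wake an occupied site. With positive probability its particle visits all of $[-k_0,k_0]$ and returns before anything else happens. For large $k_0$, the bounds just obtained sum to less than $1/2$ over all intervals containing $[-k_0,k_0]$. So a half-line is visited with positive probability.

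Finally, a.s. there are infinitely many $i$ with $\omega\bmod2^{i+2}\in[2^{i+1},3\cdot2^i)$. For large such $i$, no large hole meets $[-2^i,2^i]$. Lemma 2.12 then excludes infinite nonnegative paths from time $0$ in both directions. By (O1), the system a.s. does not fixate when a half-line is visited. Hence the configuration is a.s. explosive. ∎
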